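\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} (\emph{#2})}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\mathfrak e}
\newcommand{\jj}{\mathfrak j}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Blow-up without radiation]{Blow-up without radiation for wave maps in dimension $2+1$}
\author{Claude}
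\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct nonconstant finite energy wave maps on $\R^{2+1}$ which are constant outside a light cone, for every closed target $\M$ with $\pi_2(\M)\neq0$. They blow up without radiation, through the collision of two harmonic spheres at the tip of the cone. For the round two-sphere, such a collision exists at every positive speed below $1/\sqrt2$ and at no speed above it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is wave maps from $\R^{2+1}$ into a closed Riemannian manifold $\M$ which blow up and leave nothing behind. We show that they exist whenever $\pi_2(\M)\neq0$. Our main tool is the monotonicity formula with which Sterbenz and Tataru \cite{ST} proved that every singularity contains a harmonic sphere. In their work the formula restricts what a given solution can do. Here it is used to produce solutions.

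We regard $\M$ as a submanifold of $\R^N$, and denote by $\Pi$ the nearest point projection onto it. A wave map solves
\begin{equation}\label{wm}
\Box\Phi\perp T_\Phi\M ,\qquad\text{so that}\qquad |\Box\Phi|\lesssim|\nabla_{t,x}\Phi|^2 .
\end{equation}
Its data at time $t$ are $\Phi[t]=(\Phi(t),\partial_t\Phi(t))$, and it conserves the energy
\[
\E[\Phi]=\frac12\int_{\R^2}|\nabla_{t,x}\Phi|^2\,dx .
\]
We need the small data theory in the following form, recorded in \cite[Section 1]{ST}. Here $M_j$ localizes to space-time frequencies with $\big||\tau|-|\xi|\big|\approx2^j$.

\begin{thm}[\cite{Tao}, \cite{Tataru}]\label{small}
There is $E_0>0$ such that smooth data of energy at most $E_0$, constant outside a compact set, give rise to a global smooth solution. The solution operator extends continuously to all data of energy at most $E_0$ in $\dot H^1\times L^2$. These solutions satisfy
\begin{equation}\label{xsb}
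\sup_{j\in\mathbb Z}\,2^{j/2}\|M_j\nabla_{t,x}\Phi\|_{L^2_{t,x}}\lesssim\E[\Phi]^{1/2},
\end{equation}
and, for $\alpha<1$ close to $1$,
\begin{equation}\label{lip}
\sup_t\|\Phi[t]-\Psi[t]\|_{\dot H^\alpha\times\dot H^{\alpha-1}}\lesssim\|\Phi[0]-\Psi[0]\|_{\dot H^\alpha\times\dot H^{\alpha-1}} .
\end{equation}
\end{thm}

As in \cite{STed}, a \emph{finite energy wave map} is a map with $\Phi[\cdot]$ continuous in $\dot H^1\times L^2$ which agrees near each point with one of these solutions. It is locally a strong limit of smooth solutions, so its energy-momentum tensor $T$ is divergence free.

For large data, \cite{STed} and \cite{ST} show that blow-up at the tip of the cone
\[
C=\{(t,x):\ |x|\le t\}
\]
forces rescalings of $\Phi$ to converge to a Lorentz transform of a nonconstant harmonic sphere. In particular, finite energy solutions are global if $\M$ contains no such sphere \cite[Corollary 1.4]{ST}.

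\subsection{The Question of Radiation}

The weak limit of $\Phi[t]$ at the blow-up time is called the radiation. One would like to know which radiations occur, and first of all whether the radiation can be trivial. We say that $\Phi$ is \emph{supported in $C$} if it equals a constant $p\in\M$ for $|x|\ge t$. A nonconstant solution on $(0,1]\times\R^2$ which is supported in $C$ concentrates all of its energy at the origin.

Several results rule out such solutions in special classes. They cannot be self-similar \cite[Theorem 4.1]{ST}. For $\M=\Sp^2$, Jendrej, Yin and Zhao \cite{JYZ} recently proved that in the equivariance classes of degree at least two the radiation is never smooth, and in particular never trivial. We show that without rotational symmetry the answer is different.

Assume from now on that $\pi_2(\M)\ne0$. Write $E(\phi;U)=\frac12\int_U|\nabla\phi|^2$ for the Dirichlet energy, and identify $\Sp^2$ with $\C\cup\{\infty\}$. Let $\X$ be the class of continuous $H^1$ maps $\Sp^2\to\M$ which are not null-homotopic, and set
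\[
E_*=\inf_{\phi\in\X}E(\phi).
\]
By Sacks and Uhlenbeck \cite{SU}, this infimum is positive and is attained. We call the minimizers \emph{least spheres}. They are smooth, harmonic and conformal. If $Q$ is a least sphere and $|v|<1$, then
\[
Q_v(t,x)=Q\big(\gamma(x_1-vt),x_2\big),\qquad\gamma=(1-v^2)^{-1/2},
\]
is a wave map with energy $\gamma E_*$ and momentum $(\gamma vE_*,0)$.

\begin{defn}\label{pure}
A \emph{pure collision of speed} $v\in(0,1)$ is a finite energy wave map on $(0,1]\times\R^2$, supported in $C$, with $\E[\Phi]=2\gamma E_*$ and the following property. Along a subsequence of any sequence $t_j\to0$ there are least spheres $Q^\pm$, points $x_j^\pm$ and scales $\mu_j^\pm$ with
\[
x_j^\pm/t_j\to(\pm v,0),\qquad\mu_j^\pm/t_j\to0,
\]
such that the data at $t=0$ of $\Phi(t_j+\mu_j^\pm t,\,x_j^\pm+\mu_j^\pm x)$ converge in $H^1_{loc}\times L^2_{loc}$ to $Q^\pm_{\pm v}[0]$.
\end{defn}

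The two spheres account for all of the energy. Thus $\nabla_{t,x}\Phi(t_j)$ is the sum of their rescaled gradients, up to an error which tends to zero in $L^2$. Our first result is:

\begin{thm}\label{main1}
Let $\M$ be a closed Riemannian manifold with $\pi_2(\M)\neq0$. There is $v_0>0$ such that a pure collision of speed $v$ exists for every $v\in(0,v_0)$.
\end{thm}

No symmetry of $\M$ is assumed. The least spheres may be degenerate, branched or non-isolated.

\begin{cor}\label{cor}
The following hold.
\begin{enumerate}[A)]
\item A closed surface admits a nonconstant finite energy wave map supported in $C$ if and only if it is diffeomorphic to $\Sp^2$ or $\R P^2$.
\item If $\pi_2(\M)\neq0$, there is a nonconstant distributional wave map on $(-\infty,1)\times\R^2$, of bounded energy, which is constant for $t\le0$.
\end{enumerate}
\end{cor}

\subsection{The Question of Speed}

In the absence of branch points, the admissible speeds can be found explicitly.

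\begin{thm}\label{main2}
Assume that every least sphere in $\M$ is an immersion.
\begin{enumerate}[A)]
\item If $0<v<1/\sqrt2$, then there is a pure collision of speed $v$.
\item If $1/\sqrt2<v<1$, then there is none.
\end{enumerate}
\end{thm}

The hypothesis holds for every metric on $\Sp^2$, where the least spheres are the conformal diffeomorphisms. Part B) assumes no symmetry of the solution. The threshold does not depend on $\M$: it is the speed at which each sphere has Lorentz factor $3$ in the rest frame of the other.

We do not decide the case $v=1/\sqrt2$, and we obtain no blow-up rate. Our solutions are constructed in the energy class, and we do not claim that their data are smooth.

\medskip

Blow-up for \eqref{wm} was first constructed in equivariant classes by Krieger, Schlag and Tataru \cite{KST}, Rodnianski and Sterbenz \cite{RS}, and Rapha\"el and Rodnianski \cite{RR}. See \cite{Ca} for surfaces of revolution, \cite{KMS} for non-equivariant perturbations, \cite{JLR} for prescribed radiation, and \cite{JK}, \cite{KP} for concentric bubble towers. As far as we know, the radiation is nontrivial in all of these works. Several bubbles with different velocities are allowed by the decomposition of Grinis \cite{Gr}; see also \cite{DJKM}.

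Closest in spirit to our result are the equivariant two-bubble solutions of Jendrej \cite{J} and Jendrej and Lawrie \cite{JL}, and the towers of Hwang and Kim \cite{HK}. These have no radiation, but concentrate in infinite time. The solution of Rodriguez \cite{Ro} blows up in finite time and leaves a harmonic map behind. For related constructions for the semilinear equation, see \cite{MM} and \cite{Ka}.

The idea of solving away from the singular time and then passing to a limit goes back to Merle \cite{Me}. The use of a dipole to bring the energy strictly below a topological threshold is due to Brezis and Coron \cite{BC}. Unlike the dynamical constructions above, we use neither an approximate solution nor the linearized operator around the bubble.

\section{Overview of the Proof}

The proof rests on three ingredients.

The first is the vector field
\[
X_0=\rho^{-1}(t\partial_t+x\cdot\nabla_x),\qquad\rho=\sqrt{t^2-|x|^2},
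\]
used in \cite{ST}, and before that by Grillakis \cite{Gri} and Tao \cite{TaoIII}. In Section~\ref{s:energy} we write a wave map supported in $C$ as a damped wave map on the Poincar\'e disc $\D$, with time $s=\log t$. The $X_0$ energy becomes the Dirichlet energy plus a kinetic term, and it decreases as $s$ increases.

The second is the analysis of almost minimizing spheres in Section~\ref{s:spheres}. It takes the place of any nondegeneracy assumption.

The third is the compactness result of \cite[Proposition 5.1]{ST}. In Section~\ref{s:compact} we adapt it to solutions which are divided by their small amplitude.

In Section~\ref{s:half} we study a bubble at a point $\sigma\in(0,1)$ of the right half disc $\Omega$. Its speed is $v=2\sigma/(1+\sigma^2)$. We consider solutions which are even in $x_1$, so the bubble is attracted by its mirror image and repelled by the boundary of $\D$. The net effect is proportional to
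\begin{equation}\label{omega}
\omega(\sigma)=\frac1{4\sigma^2}-\frac1{(1-\sigma^2)^2},
\end{equation}
which is positive exactly when $\sigma<\sqrt2-1$, that is, when $v<1/\sqrt2$. The argument in Section~\ref{s:proof} then runs as follows.

\step{1}{Data below the threshold} If $\omega(\sigma)>0$, there are arbitrarily concentrated bubbles whose $X_0$ energy in $\Omega$ is strictly less than $E_*$. By monotonicity, this persists at later times.

\step{2}{Control of the tail} The energy $\T$ in a fixed annulus around the bubble controls all error terms. It changes by at most a bounded factor in unit time.

\step{3}{A virial inequality} Up to the dissipation of the $X_0$ energy, the second moment of the bubble grows at a rate comparable to $\T$.

\step{4}{Exit} Hence the bubble eventually expands to a fixed size, and it cannot drift away first. The time this takes tends to infinity as the initial scale tends to zero.

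\step{5}{The limit} We rescale the exit time to $t=1$ and pass to the limit. This gives a pure collision.

\step{6}{Fast collisions} If $\omega(\sigma)<0$, concentrated bubbles cannot lie below the threshold, whereas monotonicity forces a pure collision to do so.

\medskip

Constants may depend on $\M$ and $\sigma$.

\section{Energy Identities in the Cone}\label{s:energy}

Inside $C$ we use the coordinates $s=\log t$ and $z=x/(t+\rho)\in\D$. Then
\[
\frac xt=\kappa(z):=\frac{2z}{1+|z|^2},\qquad\psi:=\log\frac t\rho=\log\frac{1+|z|^2}{1-|z|^2}.
\]
The Minkowski metric is $-d\rho^2+\rho^2\g$, where $\g=4(1-|z|^2)^{-2}|dz|^2$. In this section $\nabla$, $\dv$, $\Delta$ and $dA$ refer to $\g$, and we have $|\nabla\psi|=|x|/t<1$.

Write $u(s,z)=\Phi(t,x)$. Then $u_s=\rho X_0\Phi$, and the differential of $\Phi$ along the hyperboloids is $Du=du+u_s\,d\psi$. For an $\R^N$ valued one-form $\xi$, let
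\[
\Sigma[\xi]=\xi\otimes\xi-\tfrac12|\xi|^2\g .
\]
This tensor is trace free and conformally invariant. For $f\in C^\infty(\D)$ define
\begin{gather}
q=u_s\cdot Du,\qquad\e=\tfrac12|\nabla u|^2+\tfrac12(1-|\nabla\psi|^2)|u_s|^2,\label{edef}\\
\jj_f=f\e-q\cdot\nabla f+\big(\Sigma[Du]+\tfrac12|u_s|^2\g\big)(\nabla f,\nabla\psi).\label{jdef}
\end{gather}

\begin{lem}\label{ident}
Let $\Phi$ be a smooth wave map which is constant near $\partial C$. Then
\begin{align}
\frac d{ds}\int_\D f\e\,dA&=-\int_\D\big(q\cdot\nabla f+f|u_s|^2\big)\,dA,\label{loc}\\
\frac d{ds}\int_\D\jj_f\,dA&=\int_\D\Big(\Sigma[Du]:\nabla^2f+\big(\tfrac12\Delta f-f\big)|u_s|^2\Big)\,dA.\label{vir}
\end{align}
\end{lem}

\begin{proof}
In the coordinates $(\tau,z)$, with $\tau=\log\rho$, the equation reads $\Phi_{\tau\tau}+\Phi_\tau-\Delta\Phi\perp T_\Phi\M$. Let $e=\frac12(|u_s|^2+|Du|^2)$ and $\Sigma'=\Sigma[Du]+\frac12|u_s|^2\g$. Pairing the equation with $\Phi_\tau$ and with $Du$ gives
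\[
\partial_\tau e=\dv q-|u_s|^2,\qquad\partial_\tau q+q=\dv\Sigma' .
\]
Therefore
\begin{align*}
\partial_\tau(fe)&=\dv(fq)-q\cdot\nabla f-f|u_s|^2,\\
\partial_\tau(fe-q\cdot\nabla f)&=\dv(fq-\Sigma'\nabla f)+\Sigma':\nabla^2f-f|u_s|^2 .
\end{align*}
A relation $\partial_\tau a=\dv b+c$, integrated over the graph $\tau=s-\psi(z)$, becomes $\frac d{ds}\int(a-b\cdot\nabla\psi)\,dA=\int c\,dA$. It remains to note that $e-q\cdot\nabla\psi=\e$.
\end{proof}

The current behind \eqref{vir} is $T(\,\cdot\,,X)$ with $X=f\partial_\rho-\rho^{-1}\nabla f$, so that $\jj_f\,dA=T(\partial_t,X)\,dx$. The choices $f=1$ and $f=e^\psi$ give $X=X_0$ and $X=\partial_t$. Hence
\begin{equation}\label{dens}
\e\,dA=T(\partial_t,X_0)\,dx,\qquad\jj_{e^\psi}\,dA=\tfrac12|\nabla_{t,x}\Phi|^2\,dx .
\end{equation}

Let $\Omega=\D\cap\{\re z>0\}$. If $\Phi$ is even in $x_1$, then \eqref{loc} with $f=1$ is the monotonicity formula of \cite{ST}, in the form
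\begin{equation}\label{mono}
m'(s)=-K(s),\qquad m=\int_\Omega\e\,dA,\qquad K=\int_\Omega|u_s|^2\,dA .
\end{equation}

Finally we translate Definition~\ref{pure} into these coordinates. If $\sigma\in(0,1)$ and $v=\kappa(\sigma)$, then
\[
e^{\psi(\sigma)}=\gamma,\qquad d\kappa(\sigma)=\tfrac2{1+\sigma^2}\operatorname{diag}(\gamma^{-1},1),\qquad t\,\partial_t\Phi=u_s-x\cdot\nabla_x\Phi .
\]
The chain rule now gives:

\begin{lem}\label{dict}
Let $a_j\to\sigma$ and $\lambda_j\to0$. Put $t_j=e^{s_j}$, $x_j=t_j\kappa(a_j)$ and $\mu_j=2t_j\lambda_j/(1+\sigma^2)$. For maps $\Phi_j$, the data at $t=0$ of $\Phi_j(t_j+\mu_jt,x_j+\mu_jx)$ converge to $Q_v[0]$ in $H^1_{loc}\times L^2_{loc}$ if and only if
\[
u_j(s_j,a_j+\lambda_jz)\to Q\ \text{ in }H^1_{loc},\qquad\lambda_j(\partial_su_j)(s_j,a_j+\lambda_jz)\to0\ \text{ in }L^2_{loc}.
\]
\end{lem}

\section{Almost Minimizing Spheres}\label{s:spheres}

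We write $B_r(a)$ for Euclidean discs in $\C$. Let $D\subset\Sp^2$ be a round disc, and let $h:D\to\R^N$ be harmonic with continuous boundary values in $\M$. If $E(h;D)$ is small, then
\begin{equation}\label{proj}
\operatorname{dist}(h,\M)\lesssim E(h;D)^{1/2},\qquad E(\Pi h;D)\le E(h;D)+CE(h;D)^{3/2}.
\end{equation}
Indeed, the first bound holds at the center of $D$ by the Poincar\'e inequality on $\partial D$, and then at every point by conformal invariance. The second follows because $|d\Pi|\le1+C\operatorname{dist}(\cdot,\M)$.

The harmonic extensions of a function on $\partial B_r(a)$ to the two sides of this circle have equal energy. That energy is at most $C$ times the energy of any extension to $B_r(a)\setminus B_{r/2}(a)$.

\begin{lem}\label{surg}
There is $\epsilon_1>0$ such that the following hold for $\phi\in\X$.
\begin{enumerate}[A)]
\item If $E(\phi;D)\le\epsilon_1$ and $h$ is the harmonic extension of $\phi|_{\partial D}$ to $D$, then
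\begin{align}
E_*&\le E(\phi;\Sp^2\setminus D)+E(h;D)+CE(h;D)^{3/2},\label{repl1}\\
E(\phi-h;D)&\le E(\phi)-E_*+CE(\phi;D)^{3/2}.\label{repl2}
\end{align}
\item If $\alpha=E(\phi;B_r(a)\setminus B_{r/2}(a))\le\epsilon_1$, then
\[
\max\big\{E(\phi;B_r(a)),\,E(\phi;\Sp^2\setminus B_r(a))\big\}\ge E_*-C\alpha .
\]
\item For every measurable set $U$,
\begin{equation}\label{conf}
\int_U|\Sigma[d\phi]|\lesssim E(\phi;U)^{1/2}\big(E(\phi)-E_*\big)^{1/2}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
A) The discs $\phi|_D$ and $\Pi h$ form a sphere of energy less than $E_*$, so they are homotopic relative to the boundary. Replacing the first by the second gives a map in $\X$, and \eqref{repl1} follows from \eqref{proj}. Since $E(\phi;D)=E(h;D)+E(\phi-h;D)$, we also get \eqref{repl2}.

B) Cut $\phi$ along $\partial B_r(a)$ and close up both pieces with projected harmonic extensions. At least one of the two resulting spheres lies in $\X$.

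C) If $\phi$ is smooth, uniformize its pullback metric plus a small multiple of the round metric. This gives reparametrizations of $\phi$ with energy arbitrarily close to its area. Hence $\operatorname{Area}(\phi)\ge E_*$, and by density this holds throughout $\X$. Let $e$ and $\mathfrak a$ be the energy and area densities. Then $|\Sigma[d\phi]|^2=2(e^2-\mathfrak a^2)\le4e(e-\mathfrak a)$, and we apply Cauchy--Schwarz.
\end{proof}

The next lemma is well known; compare \cite{SU}, \cite{DK}. We decrease $\epsilon_1$ if necessary.

\begin{lem}\label{minseq}
\begin{enumerate}[A)]
\item Let $\phi_n:\Sp^2\to\M$ be continuous $H^1$ maps with energy at most $\epsilon_1$ in every disc of some fixed radius, and let $\phi_n\rightharpoonup\phi$ in $H^1$. If all $\phi_n\in\X$, then $E(\phi)\ge E_*$. If $\phi$ is continuous, then $\phi_n$ is homotopic to $\phi$ for large $n$.
\item If $\phi_n\in\X$ and $E(\phi_n)\to E_*$, then along a subsequence there are $a_n\in\C$ and $\lambda_n>0$ such that $\phi_n(a_n+\lambda_nz)$ converges in $H^1(\Sp^2)$ to a least sphere.
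\end{enumerate}
\end{lem}

\begin{proof}
A) Let $\phi_n^\delta$ be the mollification of $\phi_n$ at scale $\delta$. For $\delta$ below the given radius it stays close to $\M$, by the Poincar\'e inequality, so $\Pi\phi_n^\delta$ is homotopic to $\phi_n$. For fixed $\delta$, we have $\Pi\phi_n^\delta\to\Pi\phi^\delta$ uniformly. As $\delta\to0$, we have $\Pi\phi^\delta\to\phi$ in $H^1$ \cite{ScU}, and also uniformly if $\phi$ is continuous. Both claims follow.

B) Following Hersch \cite{He}, compose with M\"obius maps so that the energy measures have barycenter zero. An atom of a limiting measure then has mass at most $E_*/2$. Lemma~\ref{surg}~B), applied on small annuli around it, shows that there are no atoms. By A), a weak limit $\phi$ has energy $E_*$, so the convergence is strong.

For smooth $\varphi$ and small $\delta$, the map $\Pi(\phi+\delta\varphi)$ is a strong limit of maps in $\X$, and so has energy at least $E_*$. Thus $\phi$ is weakly harmonic, and hence smooth \cite{Hel}. By A) it is a least sphere. Finally, every M\"obius map is a map $a+\lambda z$ composed with a rotation of $\Sp^2$, and the rotations form a compact group.
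\end{proof}

A least sphere $Q$ is a branched minimal immersion \cite{SU}. In a conformal coordinate around any point it has an expansion
\[
Q(\zeta)=Q(0)+\re(c\zeta^\ell)+O(|\zeta|^{\ell+1}),\qquad c\in\C^N\setminus\{0\},\quad c\cdot c=0,
\]
where the product is complex bilinear, and $\ell=1$ except at finitely many points. The Gauss equation and the Gauss--Bonnet theorem give
\[
2\pi\Big(2+\sum(\ell-1)\Big)\le E_*\max\sec_\M .
\]
Hence there is a largest order $\ell$ among all points of all least spheres. We denote it by $k$. The hypothesis of Theorem~\ref{main2} is that $k=1$.

We now show that the energy of an almost minimizer cannot decay much faster than that of a least sphere. The proof is a three circle argument in the spirit of Simon \cite{Si}.

\begin{lem}\label{doub}
There are $\epsilon_2>0$ and $C_0$, depending only on $\M$, with the following property. Let $\phi\in\X$ and $0<r<r'$, and suppose that
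\begin{gather*}
E(\phi;\Sp^2\setminus B_r(a))\le\epsilon_2,\\
\max\big\{E(\phi)-E_*,\ E(\phi;\Sp^2\setminus B_{r'}(a))\big\}\le\epsilon^2\le\epsilon_2 .
\end{gather*}
Then $E(\phi;\Sp^2\setminus B_{3r}(a))\le C_0(r'/r)^{2k+1}\epsilon^2$.
\end{lem}

\begin{proof}
We have $\epsilon>0$, since a least sphere is not constant on any open set. Put $\theta=2^{-k-1/2}$ and $\theta'=2^{-k-1/4}$. Given $r_1>0$, let
\[
\Lambda_j=E(\phi;\{|z|>2^jr_1\})^{1/2},\qquad q_j=\Lambda_{j+1}/\Lambda_j .
\]
We claim that there are $L$ and $\Lambda_*$, depending only on $\M$, such that
\begin{equation}\label{claim}
\Lambda_0\le\Lambda_*,\quad q_0\ge\theta'\quad\Longrightarrow\quad q_j\ge\theta\ \text{ whenever }\Lambda_j>L\epsilon .
\end{equation}

Let $h$ be the harmonic extension of $\phi$ from $|z|=2^jr_1$ to the exterior, and let $H_i=E(h;\{|z|>2^{j+i}r_1\})^{1/2}$. Expanding in Fourier series, we have $H_1\le H_0/2$ and $H_1^2\le H_0H_2$. Also $H_0\le\Lambda_j$. By \eqref{repl2},
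\[
|\Lambda_{j+i}-H_i|\le\delta_j\Lambda_j,\qquad\delta_j=\epsilon/\Lambda_j+C\Lambda_j^{1/2}.
\]
Consequently
\[
q_j\le\tfrac12+\delta_j,\qquad q_{j+1}\ge q_j-3\delta_j/q_j .
\]
For large $L$ and small $\Lambda_*$, the first inequality gives $q_j\le3/4$ while $\Lambda_j>L\epsilon$. The sum of $\delta_j$ over these indices is then $O(L^{-1}+\Lambda_*^{1/2})$, and we make it less than $\theta(\theta'-\theta)/3$. The second inequality now gives \eqref{claim} by induction.

If moreover $E(\phi;\{|z|>2r'\})\le\epsilon^2$, then iterating \eqref{claim} yields
\begin{equation}\label{iter}
E(\phi;\{|z|>2\varrho\})\le C_0(r'/\varrho)^{2k+1}\epsilon^2,\qquad r_1\le\varrho\le r',
\end{equation}
with $C_0$ depending only on $L$ and $k$.

Suppose that the lemma fails with this $C_0$, for maps $\phi_n$ and discs $B_{r_n}(a_n)\subset B_{r_n'}(a_n)$, with $\epsilon_2\to0$. The statement is invariant under translations and dilations, so we may assume that $\phi_n$ converges in $H^1$ to a least sphere $Q$. The energy outside $B_{r_n}(a_n)$ tends to zero, while $Q$ has energy in every open set. Hence $r_n\to\infty$, and $0\in B_{r_n}(a_n)$ for large $n$. Thus
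\[
B_{2r_n}(0)\subset B_{3r_n}(a_n),\qquad B_{r_n'}(a_n)\subset B_{2r_n'}(0).
\]
For $Q$ itself, $\Lambda_0\to0$ and $q_0\to2^{-\ell}>\theta'$ as $r_1\to\infty$, where $\ell\le k$ is its order at infinity. So for some fixed $r_1$ the hypotheses of \eqref{claim} hold for all large $n$. Then \eqref{iter} with $\varrho=r_n$ is a contradiction.
\end{proof}

\section{Two Compactness Results}\label{s:compact}

We first explain how to localize Theorem~\ref{small}. Consider smooth data with small energy $\alpha$ on a disc $B_{2r}$. Let $h$ be the harmonic extension of the map from $\partial B_{2r}$ to the exterior, and let $p'\in\M$ be close to $h(\infty)$. Outside $B_{2r}$ use the map $\Pi(p'+\chi(h-p'))$, where $\chi=1$ on $B_{4r}$ and $\chi=0$ outside $B_{8r}$. Cut off the velocity outside $B_r$, and smooth out the corner along $\partial B_{2r}$.

The result is a smooth data set which agrees with the given one on $B_r$, equals $p'$ outside $B_{8r}$, and has energy $O(\alpha+|p'-h(\infty)|^2)$. By \eqref{proj} we may take $|p'-h(\infty)|^2\lesssim\alpha$.

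\begin{lem}\label{local}
There is $\epsilon_0>0$ such that the following hold for smooth wave maps which equal $p$ outside a fixed compact set, and which have energy at most $\epsilon_0$ in every disc of a fixed radius at every time.
\begin{enumerate}[A)]
\item Such a map on $[t_0,t_1)$ continues smoothly past $t_1$.
\item A sequence of such maps on $[t_0,t_1]$ has a subsequence which converges to a finite energy wave map, in $C_tL^2_x$ and weakly in $\dot H^1\times L^2$ at each time.
\end{enumerate}
\end{lem}

\begin{proof}
A) follows from the extension above, Theorem~\ref{small} and finite speed of propagation.

For B), the energies are bounded, so a subsequence converges in $C_tL^2_x$. Near a given point, extend the data as above. Along a further subsequence we may use the same $p'$ for all $n$, and the extended data converge weakly in $H^1\times L^2$. They are constant outside a fixed disc, so they converge strongly in $\dot H^\alpha\times\dot H^{\alpha-1}$. By \eqref{lip}, their solutions converge to the solution with the limiting data. This identifies the limit near the given point.
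\end{proof}

The following is a normalized form of \cite[Proposition 5.1]{ST}.

\begin{prop}\label{comp}
Let $\Phi_n$ be smooth wave maps on an open subset of the interior of $C$. Let $\epsilon_n\to0$ and $w_n=(\Phi_n-p)/\epsilon_n$. Assume that, locally, $\nabla_{t,x}w_n$ is bounded in $L^\infty_tL^2_x$, $w_n\rightharpoonup w$ in $H^1$, and $X_0w_n\to0$ in $L^2$. Then $\Box w=0$, and $w_n\to w$ strongly in $H^1_{loc}$.
\end{prop}

\begin{proof}
By \eqref{wm}, $\Box w_n\to0$ in $L^1_{loc}$, so $\Box w=0$. Near any point, $\Phi_n$ agrees with a global solution $\tilde\Phi_n$ of energy $O(\epsilon_n^2)$. From \eqref{xsb} we get $\|M_j\Box\tilde\Phi_n\|_{L^2}\lesssim2^{j/2}\epsilon_n$. On the support of $M_j$ we have $|(\tau,\xi)|\gtrsim2^j$, so summing in $j$ gives
\[
\|\Box\tilde\Phi_n\|_{H^{-3/4}(\R^3)}\lesssim\epsilon_n .
\]
By Rellich's theorem, $\Box w_n\to0$ strongly in $H^{-1}_{loc}$. Put $y_n=w_n-w$ and test against $\beta y_n$, where $\beta\ge0$ is a cutoff. This gives
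\[
\int\beta\,\big(|\nabla_xy_n|^2-|\partial_ty_n|^2\big)\,dx\,dt\to0 .
\]
We also know that $X_0y_n\to0$ in $L^2_{loc}$. Since $X_0$ is a unit timelike vector, the form $|\nabla_xy|^2-|\partial_ty|^2+2|X_0y|^2$ is positive definite, and the conclusion follows.
\end{proof}

\section{Bubbles in the Half Disc}\label{s:half}

Fix $\sigma\in(0,1)$. Let $\Gamma=\partial\Omega\cap\partial\D$, and set
\[
R=\tfrac12\min\{\sigma,1-\sigma\},\qquad B_r=B_r(\sigma),\qquad A=B_R\setminus B_{R/2}.
\]
A function is \emph{even} if it is invariant under $z\mapsto-\bar z$. We write $\partial=\partial/\partial z$.

\subsection{The linear problem}

A \emph{principal part} at $a\in\Omega$ is a function
\[
P=\re\sum_{j=1}^kc_j(z-a)^{-j},\qquad c_j\in\C^N,
\]
where we also require $c_1\cdot c_1=0$ if $k=1$. Put
\[
W(z)=P(z)+P(-\bar z),\qquad w_P(z)=W(z)-W(1/\bar z).
\]
Then $w_P$ is the unique even function which is harmonic in $\D\setminus\{a,-\bar a\}$, vanishes on $\partial\D$, and differs from $P$ by a function regular at $a$.

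Let $d$ be the hyperbolic distance. For $b\in\D$, the Hessian of $\cosh d(\cdot,b)$ is a multiple of $\g$. Its gradient is the holomorphic vector field $Z_b=(z-b)(1-\bar bz)/(1-|b|^2)$. With $\nu$ the outer normal of a small disc, define
\begin{equation}\label{force}
F_b(P)=-\int_{\partial B_r(a)}\Sigma[dw_P](Z_b,\nu)=-4\pi\re\operatorname{Res}_a\big(Z_b\,\partial w_P\cdot\partial w_P\big).
\end{equation}

We also need a renormalized energy. For $h$ harmonic near $\Sp^2\setminus\Omega$ and $g\in H^1(\Omega)$, set
\[
\V(h,g)=E(g;\Omega)+\int_{\partial\Omega}g\cdot\partial_\nu h-E(h;\Sp^2\setminus\Omega).
\]
This is unchanged when constants are added to $h$ or $g$. If $h$ is harmonic with finite energy outside a disc $B\Subset\Omega$, and $g=0$ on $B$, then Green's formula gives
\begin{equation}\label{green}
\V(h,g)=E(h+g;\Omega\setminus B)-E(h;\Sp^2\setminus B).
\end{equation}

\begin{lem}\label{lin}
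\begin{enumerate}[A)]
\item Let $P=\re\big(c/(z-\sigma)\big)$ with $c\cdot c=0$. Then
\[
F_\sigma(P)=2\pi|c|^2\omega(\sigma),\qquad\min_{G=-P\text{ on }\Gamma}\V(P,G)=-\pi|c|^2\omega(\sigma).
\]
The minimum is attained at $G=w_P-P$.
\item There is $\sigma_0\in(0,\sqrt2-1)$ such that for $\sigma<\sigma_0$ we have $F_\sigma(P)>0$ for every principal part $P\neq0$ at $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
A) The function $H=w_P-P$ is
\[
H=\re\Big(-\frac{\bar c}{z+\sigma}-\frac{\bar cz}{1-\sigma z}+\frac{cz}{1+\sigma z}\Big),
\]
so $c\cdot\partial H(\sigma)=\frac12|c|^2\omega(\sigma)$. The residue in \eqref{force} is $-c\cdot\partial H(\sigma)$, which gives the first formula.

The function $H$ is harmonic, and $\partial_\nu(P+H)=0$ on the imaginary axis. So it minimizes the convex functional $\V(P,\cdot)$. Since $w_P\cdot\partial_\nu w_P=0$ on $\partial\Omega$, Green's formula gives
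\begin{align*}
\V(P,H)&=\frac12\int_{\partial\Omega}(H\cdot\partial_\nu P-P\cdot\partial_\nu H)\\
&=\frac12\int_{\partial B_r}(H\cdot\partial_\nu P-P\cdot\partial_\nu H)=-2\pi\re\big(c\cdot\partial H(\sigma)\big).
\end{align*}

B) Put $z=\sigma\zeta$ and $P=\re\sum c_j(\zeta-1)^{-j}$, with $\sum|c_j|^2=1$. Then $W=W_0(\zeta)$, where $W_0$ does not depend on $\sigma$. On $\partial\D$ we have $W=O(\sigma)$, so the harmonic function $W(1/\bar z)$ is $O(\sigma)$ in $\D$. Also $Z_\sigma/\sigma\to\zeta-1$ as $\sigma\to0$. Hence, uniformly in the $c_j$,
\[
F_\sigma(P)\to-\int_{|\zeta-1|=1/2}\Sigma[dW_0](\zeta-1,\nu).
\]
The vector field $\Sigma[dW_0](\zeta-1,\cdot)$ is divergence free away from the poles, and is $O(|\zeta|^{-3})$ at infinity. On the imaginary axis, $\partial_1W_0=0$. By the divergence theorem in the right half plane, the limit equals
\[
\frac12\int_{\re\zeta=0}|\partial_2W_0|^2 .
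\]
This is positive, since otherwise $W_0$ would have constant Cauchy data on the axis. The admissible coefficients form a compact set, and B) follows.
\end{proof}

\subsection{Trapped maps}

Fix $p\in\M$ and $0<r_0\le R/12$, and let $\eta>0$ be small. Consider smooth maps $u:\overline\Omega\to\M$ which equal $p$ near $\Gamma$. The \emph{tail} of $u$ is
\[
\T(u)=E(u;A).
\]
When $\T(u)$ is small, the \emph{cap} $\hat u:\Sp^2\to\M$ is defined to be $u$ on $B_R$ and $\Pi h$ outside, where $h$ is the harmonic extension of $u|_{\partial B_R}$. It depends continuously on $u$ in the uniform norm. We call $u$ \emph{trapped} if
\[
E(u;\Omega)<E_*,\qquad E(u;\Omega\setminus B_{r_0})\le\eta,\qquad\hat u\in\X .
\]

For a trapped map we have $E_*\le E(\hat u)\le E(u;B_R)+C\T(u)$. Therefore
\begin{equation}\label{trap1}
0<E_*-E(u;B_R)\lesssim\T(u),\qquad E(\hat u)-E_*+E(\hat u;\Sp^2\setminus B_{R/2})\lesssim\T(u).
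\end{equation}
The first bound also controls $E(u;\Omega\setminus B_R)$. Together with Lemma~\ref{doub}, applied with $r=R/12$ and $r'=R/2$, this gives
\begin{equation}\label{trap2}
E(u;\Omega\setminus B_{R/4})\lesssim\T(u).
\end{equation}
These constants do not depend on $r_0$ or $\eta$.

\begin{lem}\label{noconc}
Let $\epsilon'>0$, and let $\eta$ be small in terms of $\epsilon'$. For each $\delta>0$ there is $r>0$ such that every trapped map with $\T(u)\ge\delta$ has energy at most $\epsilon'$ in every disc of radius $r$.
\end{lem}

\begin{proof}
Otherwise there are trapped maps $u_n$ with $\T(u_n)\ge\delta$ and energy greater than $\epsilon'$ in $B_{r_n}(b_n)$, where $r_n\to0$. These discs meet $B_{r_0}$. Choose $\varrho_n\in[r_n,\sqrt{r_n}]$ so that the energy in $B_{\varrho_n}(b_n)\setminus B_{\varrho_n/2}(b_n)$ tends to zero.

Outside $B_{\varrho_n}(b_n)$, the cap has energy at most $E_*+C\eta-\epsilon'\le E_*-\epsilon'/2$. By Lemma~\ref{surg}~B), it has energy at least $E_*-o(1)$ inside. This disc is disjoint from $A$, and $E(u_n;\Omega)<E_*$. Hence $\T(u_n)\to0$, a contradiction.
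\end{proof}

The next result describes trapped maps with small tails.

\begin{prop}\label{tail}
Let $u_n$ be trapped, with $\epsilon_n^2=\T(u_n)\to0$, and let $w_n=(u_n-p)/\epsilon_n$. Along a subsequence the following hold.
\begin{enumerate}[A)]
\item There are $a_n\to a\in\overline B_{r_0}$ and $\lambda_n\to0$ such that $\hat u_n(a_n+\lambda_nz)$ converges in $H^1(\Sp^2)$ to a least sphere. We say that $u_n$ \emph{concentrates at} $a$.
\item There are a principal part $P\neq0$ at $a$ and a function $G\in H^1(\Omega)$, with $G=-P$ on $\Gamma$, such that
\[
w_n\rightharpoonup P+G\ \text{ in }H^1(\Omega\setminus B_r(a))\text{ for all }r>0,\qquad\V(P,G)\le0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
A) By \eqref{trap1}, $\hat u_n$ is a minimizing sequence whose energy outside $B_{R/2}$ tends to zero. Apply Lemma~\ref{minseq}. As in the proof of Lemma~\ref{doub}, we get $\lambda_n\to0$ and $a_n\in B_{R/2}$. The limit $a$ lies in $\overline B_{r_0}$ because $\eta<E_*$.

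B) By A) and Lemma~\ref{doub},
\begin{equation}\label{growth}
\limsup_n\epsilon_n^{-2}E(\hat u_n;\Sp^2\setminus B_r(a))\lesssim r^{-2k-1},\qquad0<r\le R/4 .
\end{equation}
Together with \eqref{trap2} and the boundary condition on $\Gamma$, this gives a weak limit $w$.

Let $h_{n,r}$ be the harmonic extension of $w_n$ from $\partial B_r(a)$ to the exterior. Let $g_{n,r}=w_n-h_{n,r}$ in $\Omega\setminus B_r(a)$, extended by zero to $B_r(a)$. Apply Lemma~\ref{surg}~A) to $\hat u_n$, with $D=\Sp^2\setminus B_r(a)$. By \eqref{growth}, the terms with exponent $3/2$ are $o(\epsilon_n^2)$. From \eqref{repl2} and \eqref{trap1} we obtain, uniformly in $r\le\varrho\le R/4$,
\begin{equation}\label{gbound}
\limsup_nE(g_{n,r};\Omega)\lesssim1,\qquad\limsup_nE(h_{n,r};\Sp^2\setminus B_\varrho(a))\lesssim\varrho^{-2k-1}.
\end{equation}
From \eqref{repl1}, \eqref{green} and $E(u_n;\Omega)<E_*$ we obtain
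\begin{equation}\label{Vneg}
\limsup_n\V(h_{n,r},g_{n,r})\le0 .
\end{equation}

As $n\to\infty$, $h_{n,r}$ converges to a harmonic function $h_r$, smoothly away from $\overline{B_r(a)}$. Also $g_{n,r}\rightharpoonup g_r$ in $H^1(\Omega)$. Now let $r\to0$ along a sequence. By \eqref{gbound}, we may assume that $h_r-h_r(\infty)$ converges to a function $P$ which is harmonic on $\Sp^2\setminus\{a\}$. Its energy outside $B_\varrho(a)$ is $O(\varrho^{-2k-1})$, so its pole has order at most $k$. Likewise $g_r+h_r(\infty)\rightharpoonup G$ in $H^1(\Omega)$, and $w=P+G$. Lower semicontinuity in \eqref{Vneg} gives $\V(P,G)\le0$.

Suppose that $P=0$. Then $\nabla h_r\to0$ uniformly outside $B_{R/2}$. By \eqref{gbound} and \eqref{Vneg}, $\limsup_nE(g_{n,r};\Omega)\to0$ as $r\to0$. Hence $E(w_n;A)\to0$, whereas $E(w_n;A)=1$. So $P\neq0$.

It remains to check that $c_1\cdot c_1=0$ when $k=1$. Let $A_\varrho=B_{2\varrho}(a)\setminus B_\varrho(a)$. The first bound in \eqref{gbound}, for $r\ll\varrho$, gives $\limsup_nE(w_n-P;A_\varrho)\lesssim1$. We also have $E(P;A_\varrho)=O(\varrho^{-2})$. Applying \eqref{conf} to $\hat u_n$, we conclude that
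\[
\int_{A_\varrho}|\Sigma[dP]|=O(\varrho^{-1}).
\]
The left side is a positive constant times $|c_1\cdot c_1|\varrho^{-2}$. Let $\varrho\to0$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{s:proof}

Let $v=\kappa(\sigma)$. Up to the end of Section~\ref{ss:limit} we assume that
\[
\sigma<\sigma_0,\qquad\text{or}\qquad k=1\ \text{ and }\ \sigma<\sqrt2-1,
\]
and we construct a pure collision of speed $v$. This proves Theorem~\ref{main1} and Theorem~\ref{main2}~A). In both cases $\omega(\sigma)>0$. By Lemma~\ref{lin}, continuity and compactness, we may take $r_0$ so small that
\begin{equation}\label{pos}
F_b(P)>0\quad\text{for all }a,b\in\overline B_{r_0}\text{ and all principal parts }P\neq0\text{ at }a .
\end{equation}
We shall decrease $r_0$ once more below, and $\eta$ is chosen last.

A \emph{trapped solution} is a smooth wave map, even in $x_1$ and equal to $p$ near $\partial C$, such that $m(s)<E_*$ and $u(s)$ is trapped on the interval considered. We write $\T(s)=\T(u(s))$.

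\subsection{Data below the threshold}

Choose a least sphere $Q$ which is not branched at infinity, and let $p=Q(\infty)$. With $Q^\lambda(z)=Q((z-\sigma)/\lambda)$, we have in $C^1$ away from $\sigma$
\[
Q^\lambda=p+\lambda P+O(\lambda^2),\qquad P=\re\frac c{z-\sigma},\quad c\neq0,\quad c\cdot c=0 .
\]
Both $P$ and $w_P$ take values in $T_p\M$, and $\V(P,w_P-P)<0$ by Lemma~\ref{lin}. We cut off $w_P$ near $\Gamma$, and cut off $w_P-P$ logarithmically near $\sigma$. This gives a smooth function $G:\overline\Omega\to T_p\M$ with
\[
G=0\text{ near }\sigma,\qquad G=-P\text{ near }\Gamma,\qquad\V(P,G)<0 .
\]
Let $\beta$ be a cutoff which equals $0$ on $B_R$ and $1$ near $\Gamma$, and set
\[
u^\lambda=\Pi\big(Q^\lambda+\lambda G-\beta\,(Q^\lambda-p-\lambda P)\big).
\]
This map equals $Q^\lambda$ near $\sigma$ and $p$ near $\Gamma$. Away from $\sigma$ it is $p+\lambda(P+G)+O(\lambda^2)$. By \eqref{green}, for small $\lambda$,
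\[
E(u^\lambda;\Omega)=E_*+\lambda^2\V(P,G)+O(\lambda^3)<E_* .
\]
Extend $u^\lambda$ evenly to $\D$, and smooth it symmetrically near the imaginary axis, keeping the strict inequality. Its cap is uniformly close to $Q^\lambda$, so it is trapped.

Take $\lambda=\lambda_n\to0$. Let $\Phi_n$ be the smooth solution with data $u=u^{\lambda_n}$ and $u_s=0$ at $t=1$. It is even, and by finite speed of propagation it equals $p$ near $\partial C$ for $t\ge1$. The data concentrate at $\sigma$, and $Q$ is conformal. By \eqref{jdef} and \eqref{dens},
\begin{equation}\label{data}
m_n(0)<E_*,\qquad\T_n(0)\to0,\qquad\E[\Phi_n]\to2\gamma E_* .
\end{equation}

\subsection{Control of the tail}

For a trapped solution, \eqref{edef} and \eqref{trap1} give
\begin{equation}\label{kin}
E_*-m(s)+\int_\Omega(1-|\nabla\psi|^2)|u_s|^2\,dA\lesssim\T(s).
\end{equation}
Let $0\le\varphi\le1$ be a cutoff which equals $1$ on $A$ and is supported in $B_{3R/2}\setminus\overline B_{R/4}$. Put $\tilde\T=\int\varphi\e\,dA$. By \eqref{trap2}, \eqref{kin} and \eqref{loc}, we have $\tilde\T\approx\T$ and $|\tilde\T'|\lesssim\tilde\T$. Hence
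\begin{equation}\label{gron}
\T(s)\le Ce^{C|s-s'|}\,\T(s').
\end{equation}

Next, \eqref{conf}, \eqref{trap1} and \eqref{kin} show that for bounded $f$ and $\nabla f$,
\begin{equation}\label{japprox}
\int_{B_R}|\jj_f-f\e|\,dA\lesssim\T^{1/2}.
\end{equation}

\begin{lem}\label{reg}
Let $r_0$ and $\eta$ be small enough. For each $\delta>0$ there is $r>0$ with the following property. If a trapped solution has $\E[\Phi]\le2\gamma E_*+\epsilon_0/4$ and $\T(s)\ge\delta$, then at time $t=e^s$ its energy in every disc of radius $rt$ is at most $\epsilon_0$.
\end{lem}

\begin{proof}
By \eqref{dens} and \eqref{japprox}, the region corresponding to $B_{r_0}$ carries energy at least $\gamma E_*-C(r_0+\eta^{1/2})$. So does its mirror image. Thus the energy outside these two regions is at most $\epsilon_0/2$. Inside them, the energy density is bounded by a multiple of $\e$. The kinetic part of $\e$ has integral $O(\eta)$ by \eqref{kin}, and Lemma~\ref{noconc} applies to the remaining part.
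\end{proof}

We now fix $r_0$. We also take $\eta$ so small that, by Lemma~\ref{noconc} and \eqref{trap1}, caps with $\T\ge\delta$ have energy at most $\epsilon_1$ in all discs of some radius depending on $\delta$.

\subsection{A virial inequality}

Let $\chi$ be a cutoff which equals $1$ near $\overline B_{R/2}$ and is supported in $B_R$. For $b\in\overline B_{r_0}$ define
\[
f_b=\chi\cdot\big(\cosh d(\cdot,b)-1\big),\qquad J_b(s)=\int_\Omega\jj_{f_b}\,dA .
\]
The trace free part of $\nabla^2f_b$ is supported in $A$. Hence \eqref{vir}, \eqref{kin} and \eqref{japprox} give
\begin{equation}\label{Jbounds}
|J_b'|\lesssim\T,\qquad J_b=\int f_b\,\e\,dA+O(\T^{1/2}).
\end{equation}

\begin{prop}\label{key}
If $\eta$ is small enough, there is $c_0>0$ such that every solution which is trapped on $[s,s+1]$ satisfies
\[
J_b(s+1)-J_b(s)+c_0^{-1}\int_s^{s+1}K\ \ge\ c_0\,\T(s),\qquad b\in\overline B_{r_0}.
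\]
\end{prop}

\begin{proof}
By scaling we may take $s=0$. Suppose that the inequality fails with $\eta=c_0=1/n$, for solutions $u_n$ and points $b_n\to b$. Let $\epsilon_n^2=\T_n(0)\to0$. By \eqref{gron}, $\T_n\approx\epsilon_n^2$ on $[0,1]$. The first bound in \eqref{Jbounds} then shows that
\begin{equation}\label{fail}
\int_0^1K_n=o(\epsilon_n^2),\qquad\limsup_n\epsilon_n^{-2}\big(J_{b_n}(1)-J_{b_n}(0)\big)\le0 .
\end{equation}
Apply Proposition~\ref{tail} to $u_n(0)$. We obtain a point $a$, a principal part $P\neq0$, and a weak limit $w=P+G$ of $w_n(0)$, where $w_n=(u_n-p)/\epsilon_n$. We extend $w$ evenly.

For each $f\in C_c^\infty(\Omega)$, \eqref{loc} and \eqref{kin} show that $\frac d{ds}\int f\e_n\,dA=O(\epsilon_n)$. So the energy of $\hat u_n(s)$ outside any disc $B_r(a)$ tends to zero uniformly on $[0,1]$. By Lemma~\ref{doub}, \eqref{trap2} and \eqref{kin}, the first derivatives of $w_n$ are bounded in $L^\infty_sL^2_{loc}$ on
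\[
(0,1)\times\big(\D\setminus\{a,-\bar a\}\big).
\]
By \eqref{fail}, $\partial_sw_n\to0$ in $L^2$. Hence $w_n$ converges weakly on this set to the time independent function $w$.

Proposition~\ref{comp} now shows that the convergence is strong in $H^1_{loc}$, and that $w$ is harmonic in $\D\setminus\{a,-\bar a\}$. Since $G\in H^1(\Omega)$, the singularity of $w-P$ at $a$ is removable. Also $w$ is even and vanishes on $\partial\D$. Therefore $w=w_P$.

Integrate \eqref{vir} over $[0,1]$, divide by $\epsilon_n^2$, and let $n\to\infty$. The uniform $L^\infty_sL^2$ bound takes care of times near $0$ and $1$. We find
\[
\epsilon_n^{-2}\big(J_{b_n}(1)-J_{b_n}(0)\big)\to\int_A\Sigma[dw_P]:\nabla^2f_b\,dA=F_b(P).
\]
The last equality holds because $\Sigma[dw_P]$ is divergence free in $A$, while $\nabla f_b$ equals $Z_b$ on the inner boundary of $A$ and vanishes on the outer one. By \eqref{pos}, $F_b(P)>0$. This contradicts \eqref{fail}.
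\end{proof}

The parameter $\eta$ is now fixed.

\subsection{Exit from the trapped region}

For large $n$, let $[0,S_n)$ be the maximal interval in $s$ on which $\Phi_n$ is smooth and $E(u_n(s);\Omega\setminus B_{r_0})<\eta$. By \eqref{mono} and the continuity of the cap, $\Phi_n$ is trapped on this interval. By \eqref{mono} and \eqref{kin},
\begin{equation}\label{deficit}
E_*-m_n(0)+\int_0^sK_n=E_*-m_n(s)\lesssim\T_n(s).
\end{equation}
In particular $\T_n$ has a positive lower bound, which depends on $n$.

The functionals $J_b$ are bounded, and $\int K_n\le E_*$. Summing Proposition~\ref{key} and using \eqref{gron}, we get
\begin{equation}\label{sum}
\int_0^{S_n}\T_n(s)\,ds\lesssim1 .
\end{equation}
Hence $S_n<\infty$. By Lemma~\ref{reg} and Lemma~\ref{local}~A), $\Phi_n$ stays smooth past $S_n$. Therefore it is trapped on $[0,S_n]$, and
\begin{equation}\label{exit}
E(u_n(S_n);\Omega\setminus B_{r_0})=\eta .
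\end{equation}

We next show that the bubble does not move while it is small.

\begin{lem}\label{drift}
Let $n_j\to\infty$ and $s_j\in[0,S_{n_j}]$, with $\T_{n_j}(s_j)\to0$. Then along a subsequence $u_{n_j}(s_j)$ concentrates at $\sigma$.
\end{lem}

\begin{proof}
By Proposition~\ref{tail}, a subsequence concentrates at some $a\in\overline B_{r_0}$. From \eqref{Jbounds} and \eqref{kin}, the functional $J_a$ of $\Phi_{n_j}$ satisfies
\[
J_a(s_j)\to0,\qquad J_a(0)\to E_*\big(\cosh d(\sigma,a)-1\big).
\]
Sum Proposition~\ref{key} over the unit intervals in $[0,\lfloor s_j\rfloor]$. On the remaining interval use \eqref{Jbounds} and \eqref{gron}. In view of \eqref{deficit}, this gives
\[
J_a(s_j)-J_a(0)\ge-C\,\T_{n_j}(s_j)\to0 .
\]
Hence $a=\sigma$.
\end{proof}

Concentration at $\sigma$ is incompatible with \eqref{exit}. Therefore
\begin{equation}\label{big}
\liminf_n\T_n(S_n)>0 .
\end{equation}
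Since $\T_n(0)\to0$, it follows from \eqref{gron} that $S_n\to\infty$.

Lemma~\ref{drift} has one more consequence. In its setting, \eqref{kin} and Lemma~\ref{dict} show that the data of $\Phi_{n_j}$ at the times $e^{s_j}$ converge as in Definition~\ref{pure}, with $Q^-(z)=Q^+(-\bar z)$. The two limits have total energy $2\gamma E_*$. By \eqref{data}, the energy outside the regions corresponding to $B_R$ and its mirror image tends to zero.

\subsection{The limit}\label{ss:limit}

Let $\Psi_n(t,x)=\Phi_n(e^{S_n}t,e^{S_n}x)$. From now on $u_n$ and $\T_n$ refer to $\Psi_n$, and $s\in[-S_n,0]$. By \eqref{big} and \eqref{gron},
\[
\T_n(s)\gtrsim e^{-C|s|}.
\]
Lemma~\ref{reg} therefore gives a radius $r(t)>0$, independent of $n$, such that $\Psi_n$ has energy at most $\epsilon_0$ in all discs of radius $r(t)$ at all times in $[t,1]$. By Lemma~\ref{local}~B), a subsequence converges to a finite energy wave map $\Phi$ on $(0,1]\times\R^2$, supported in $C$.

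The functions $\tilde\T_n$ are uniformly Lipschitz, so we may assume that they converge. By \eqref{sum} the limit is integrable. Hence
\begin{equation}\label{decay}
\lim_{s\to-\infty}\limsup_n\T_n(s)=0 .
\end{equation}
We claim that
\begin{equation}\label{strong}
\lim_{t\to0}\limsup_n\|\nabla_{t,x}(\Psi_n-\Phi)(t)\|_{L^2}=0 .
\end{equation}
By weak lower semicontinuity, any part of $\nabla_{t,x}\Psi_n$ which is small in this iterated limit makes a small contribution to \eqref{strong}. This applies to the part outside the regions corresponding to $B_R$ and its mirror image, by \eqref{decay}, the remark following \eqref{big}, and a diagonal argument. It also applies to $\partial_su_n$ on $B_R$, by \eqref{kin}.

It remains to consider $\nabla u_n$ on $B_R$. Fix $s$, and let $\phi$ be a weak limit of the caps $\hat u_n(s)$ along a subsequence. On $B_R$ it agrees with the slice $u(s)$ of $\Phi$. The caps satisfy the hypothesis of Lemma~\ref{minseq}~A), so $E(\phi)\ge E_*$. By \eqref{trap1}, along this subsequence,
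\[
\limsup_nE(\hat u_n(s)-\phi)=\limsup_nE(\hat u_n(s))-E(\phi)\lesssim\limsup_n\T_n(s).
\]
Together with \eqref{decay}, this proves \eqref{strong}.

Now let $t_j\to0$. Choose $n_j\to\infty$ so fast that $\Psi_{n_j}$ is defined at time $t_j$, $\T_{n_j}(\log t_j)\to0$, and
\[
\|\nabla_{t,x}(\Psi_{n_j}-\Phi)(t_j)\|_{L^2}+r(t_j)^{-1}\|(\Psi_{n_j}-\Phi)(t_j)\|_{L^2}\to0 .
\]
Along a subsequence, the data $\Psi_{n_j}[t_j]$ converge as in Definition~\ref{pure}. Their scales satisfy $\mu_j^\pm\gtrsim r(t_j)$, since we may assume that $\epsilon_0<E_*$. Hence $\Phi[t_j]$ converges in the same way. By conservation of energy,
\[
\E[\Phi]=\lim_j\E[\Psi_{n_j}]=2\gamma E_* .
\]
So $\Phi$ is a pure collision of speed $v$. This completes the proof of Theorem~\ref{main1} and of Theorem~\ref{main2}~A).

\subsection{Fast collisions}

We prove Theorem~\ref{main2}~B). Assume that $k=1$ and that $\Phi$ is a pure collision of speed $v=\kappa(\sigma)$, with $\omega(\sigma)<0$. Let $p$ be its value outside $C$.

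Following \cite{ST}, let $X_\epsilon$ be the translate of $X_0$ with vertex at $(-\epsilon,0)$. It is smooth near the support of $T$. By the translated form of \eqref{loc}, which is a consequence of $\dv T=0$, the quantity
\[
m_\epsilon(t)=\int T(\partial_t,X_\epsilon)\,dx
\]
is nonincreasing in $t$.

Fix $\delta>0$. At time $t'$, the field $X_{\delta t'}$ is a bounded continuous function of $x/t'$ on the support of $T$. So Definition~\ref{pure} determines the limit of $m_{\delta t'}(t')$ as $t'\to0$, in terms of the energy and momentum of the two spheres. As $\delta\to0$, this limit tends to $2\gamma^2(1-v^2)E_*=2E_*$. By monotonicity, for each fixed $t$ there is a sequence $\epsilon_j\to0$ with $\limsup_jm_{\epsilon_j}(t)\le2E_*$.

In the coordinates attached to the translated cone, $\Phi(t)$ equals $p$ near $\partial\D$. Passing to the limit by means of \eqref{edef} and \eqref{dens}, we obtain for every $s\le0$
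\[
u(s)-p\in H^1_0(\D),\qquad E(u(s);\D)+\frac12\int_\D(1-|\nabla\psi|^2)|u_s|^2\,dA\le2E_* .
\]

The maps $u(s)$ concentrate as $s\to-\infty$, so $u_s$ cannot vanish for all large negative $s$. Hence there are $s_j\to-\infty$ with $E(u(s_j);\D)<2E_*$. After passing to a subsequence and, if necessary, reflecting in $x_1$, we have $E(u(s_j);\Omega)<E_*$. By Lemma~\ref{dict}, along a further subsequence,
\[
u(s_j,a_j+\lambda_jz)\to Q^+\ \text{ in }H^1_{loc},\qquad a_j\to\sigma,\quad\lambda_j\to0 .
\]
By density \cite{ScU}, we can replace $u(s_j)$ by smooth maps $u_j$ which equal $p$ near $\partial\D$ and have the same two properties.

Since $E(Q^+)=E_*$, we have $E(u_j;\Omega\setminus B_r)\to0$ for every $r>0$. The rescaled caps converge to $Q^+$ in $H^1(\Sp^2)$, so they lie in $\X$ by Lemma~\ref{minseq}~A). Thus, with $r_0=R/12$ and $\eta$ small, the $u_j$ are trapped for large $j$, and they concentrate at $\sigma$.

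Proposition~\ref{tail} now gives $P=\re\big(c/(z-\sigma)\big)$, with $c\neq0$ and $c\cdot c=0$, and a function $G$ equal to $-P$ on $\Gamma$ with $\V(P,G)\le0$. But Lemma~\ref{lin}~A) gives
\[
\V(P,G)\ge-\pi|c|^2\omega(\sigma)>0 .
\]
This contradiction completes the proof. \qed

\subsection{Proof of Corollary \ref{cor}}

A) For $\Sp^2$ and $\R P^2$ we apply Theorem~\ref{main1}. The other closed surfaces contain no nonconstant harmonic spheres \cite{EW}. By \cite[Corollary 1.4]{ST}, a finite energy wave map into one of them extends continuously in the energy space to $t=0$. If it is supported in $C$, its energy is therefore zero.

B) Extend a pure collision by its constant value to $t\le0$. The result solves \eqref{wm} away from the origin, and the nonlinear term is in $L^\infty_tL^1_x$. Cutting off a test function at distance $r$ from the origin produces an error $O(r)$. So the equation holds across the origin as well. \qed

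\begin{thebibliography}{99}

\bibitem{BC} H. Brezis and J.-M. Coron, \emph{Large solutions for harmonic maps in two dimensions}, Comm. Math. Phys. 92 (1983).

\bibitem{Ca} C. I. C\^arstea, \emph{A construction of blow up solutions for co-rotational wave maps}, Comm. Math. Phys. 300 (2010).

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Universality of blow up profile for small blow up solutions to the energy critical wave map equation}, Int. Math. Res. Not. (2018); arXiv:1612.04927.

\bibitem{DK} F. Duzaar and E. Kuwert, \emph{Minimization of conformally invariant energies in homotopy classes}, Calc. Var. Partial Differential Equations 6 (1998).

\bibitem{EW} J. Eells and J. C. Wood, \emph{Restrictions on harmonic maps of surfaces}, Topology 15 (1976).

\bibitem{Gri} M. Grillakis, \emph{On the wave map problem}, Contemp. Math. 263 (2000).

\bibitem{Gr} R. Grinis, \emph{Quantization of time-like energy for wave maps into spheres}, Comm. Math. Phys. 352 (2017).

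\bibitem{Hel} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.

\bibitem{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris 270 (1970).

\bibitem{HK} S. Hwang and K. Kim, \emph{Construction of infinite time bubble tower solutions to critical wave maps equation}, arXiv:2603.01793.

\bibitem{J} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. 141 (2019).

\bibitem{JK} J. Jendrej and J. Krieger, \emph{Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, preprint, 2025.

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Two-bubble dynamics for threshold solutions to the wave maps equation}, Invent. Math. 213 (2018).

\bibitem{JLR} J. Jendrej, A. Lawrie and C. Rodriguez, \emph{Dynamics of bubbling wave maps with prescribed radiation}, arXiv:1908.08512.

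\bibitem{JYZ} J. Jendrej, Y. Yin and L. Zhao, \emph{Nonexistence of blow-up solutions with smooth radiation for energy-critical equivariant wave maps}, arXiv:2607.04952.

\bibitem{Ka} I. Kadar, \emph{Smooth finite time singularity formation without quantization}, arXiv:2603.14985.

\bibitem{KMS} J. Krieger, S. Miao and W. Schlag, \emph{A stability theory beyond the co-rotational setting for critical wave maps blow up}, preprint, 2020.

\bibitem{KP} J. Krieger and J. M. Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.

\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).

\bibitem{MM} Y. Martel and F. Merle, \emph{Construction of multi-solitons for the energy-critical wave equation in dimension 5}, Arch. Ration. Mech. Anal. 222 (2016).

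\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).

\bibitem{RR} P. Rapha\"el and I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. IH\'ES 115 (2012).

\bibitem{RS} I. Rodnianski and J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010).

\bibitem{Ro} C. Rodriguez, \emph{Threshold dynamics for corotational wave maps}, arXiv:1809.01745.

\bibitem{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981).

\bibitem{ScU} R. Schoen and K. Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. 18 (1983).

\bibitem{Si} L. Simon, \emph{Isolated singularities of extrema of geometric variational problems}, Lecture Notes in Math. 1161, Springer, 1985.

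\bibitem{STed} J. Sterbenz and D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, Comm. Math. Phys. 298 (2010); arXiv:0906.3384.

\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010); arXiv:0907.3148.

\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).

\bibitem{TaoIII} T. Tao, \emph{Global regularity of wave maps III. Large energy from $\R^{1+2}$ to hyperbolic spaces}, preprint, 2008.

\bibitem{Tataru} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. 127 (2005).

\end{thebibliography}

\end{document}
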